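\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Free actions of homeomorphism groups detect dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the homeomorphism group of the $(n+1)$--cube has a free action which is not Borel reducible to any free action of the homeomorphism group of a compact $n$--manifold, and that rigid $(n+1)$--dimensional continua are not classifiable using rigid $n$--dimensional compacta as invariants.
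\end{abstract}

\section{Introduction}

Let $K$ be a {\bf compactum}, that is, a compact metrizable space, and let $\H(K)$ be its Polish group of homeomorphisms. Many classification problems are orbit equivalence relations of $\H(K)$: conjugacy of homeomorphisms, conjugacy of group actions, ambient equivalence of closed sets. It is natural to ask whether such problems become harder as the dimension of $K$ grows. In low dimensions the following is known.
\begin{enumerate}
\item If $\dim K=0$, then every Borel action of $\H(K)$ is classifiable by countable structures.
\item Conjugacy in $\H([0,1])$ is classifiable by countable structures, while conjugacy in $\H([0,1]^2)$ is not \cite{Hjorth}.
\item Conjugacy in $\H(\mathcal S)$ is not classifiable by countable structures, where $\mathcal S$ is the Sierpi\'nski carpet \cite{KP}.
\end{enumerate}
All three statements use the same benchmark, and Hjorth's theory of turbulence, which lies behind (2) and (3), only obstructs classification by that benchmark. Kulshreshtha and Panagiotopoulos \cite{KP} point to the need for a higher dimensional version of this theory, which could tell one positive dimension from another, and for obstructions to classification by actions of $\H(K)$ when $\dim K\leq 1$. We provide such an obstruction in every dimension, for invariants which have only countably many automorphisms.

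Let $E,F$ be equivalence relations on standard Borel spaces $X,Y$, and let $A\subseteq X$ and $B\subseteq Y$. We say that $(A,E)$ is {\bf Borel reducible} to $(B,F)$ if there is a Borel map $f\colon X\to Y$ with $f(A)\subseteq B$ so that $xEx'\iff f(x)Ff(x')$ for all $x,x'\in A$. Actions are identified with their orbit equivalence relations. Compacta are coded by points of the hyperspace $\K(Q)$ of the Hilbert cube $Q$, and actions of the free group $\mathbb F_\infty$ on $K$ by points of $\H(K)^{\N}$. Manifolds are topological and may have boundary.

\begin{theorem}\label{T:manifolds}
Let $M$ and $N$ be compact manifolds with $1\leq\dim M<\dim N$.
\begin{enumerate}
\item There is a free continuous action of $\H(N)$ on a Polish space which is not Borel reducible to any Borel action of $\H(M)$ with countable stabilizers.
\item Conjugacy of those actions of $\mathbb F_\infty$ on $N$ which have trivial centralizer is not Borel reducible to conjugacy of those actions on $M$ which have countable centralizer.
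\end{enumerate}
\end{theorem}

Since $\H([0,1]^n)$ is a closed subgroup of $\H([0,1]^{n+1})$, every free Borel action of the former is Borel reducible to a free action of the latter, by inducing \cite[Theorem 3.5.2]{Gao}. Hence the free actions of the groups $\H([0,1]^n)$ form a strictly increasing hierarchy. Our second theorem is about the classification of the spaces themselves. A compactum is {\bf rigid} if its only homeomorphism is the identity.

\begin{theorem}\label{T:continua}
Let $n\geq 1$. Homeomorphism of rigid $n$--dimensional continua is not Borel reducible to either of the following:
\begin{enumerate}
\item homeomorphism of compacta of dimension less than $n$ with countable homeomorphism group;
\item a Borel action of $\H(K)$ with countable stabilizers, where $K$ is a compactum of dimension less than $n$ or a compact $n$--manifold.
\end{enumerate}
\end{theorem}

So the complexity of rigid continua of dimension at most $n$ strictly increases with $n$. The case $n=2$ gives an obstruction for the homeomorphism groups of all curves, the carpet included. The manifold case of (2) shows that the gap between the interval and general curves, which \cite{KP} exhibits for conjugacy, has a counterpart in every dimension.

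The hypothesis on stabilizers is used in an essential way, and we make no claim without it. In particular, we do not separate the unrestricted homeomorphism relations of $n$--dimensional compacta studied in \cite{CG,DV}. A similar restriction is familiar for countable groups: $\mathbb F_2$ induces a universal countable Borel equivalence relation, and only its free actions, being treeable, remember that it is one--dimensional; see \cite{JKL}.

The proof replaces the chains of Hjorth's local orbits by $n$--dimensional cubes of group elements. A reduction yields a cocycle of homeomorphisms. Below dimension $n$, Lebesgue's covering theorem shows that each point is sent to almost the same place by two elements on opposite faces of the cube. Such coincidences generate a Lie subalgebra of codimension less than $n$, and the M\"obius group of $S^n$ has no proper subalgebra that large. It follows that certain large group elements act almost trivially. For $n$--manifolds there is no dimension to spare, and we obtain the coincidences from equicontinuity and invariance of domain instead.

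Finally, we mention the closest earlier work. The first step of Lemma \ref{L:cocycle} is Hjorth's orbit continuity argument \cite[Chapter 3]{Hjorth}, and our setting is close to the compact metrizable structures of \cite{RZ}. The relation $E_n$ below is a variant of the coset relations $L^{\N}/c(L)$ of Ding and Zheng \cite{DZ}, who compare such relations with one another. We distinguish our continua by the topological type of sequences, which Li and Peng \cite{LP} used to show that pointed minimal systems are not classifiable by countable structures. Games were used as obstructions to reducibility in \cite{LuP}, and a different notion of dimension obstructs $*$--reductions in \cite{KrP}. By Pontryagin duality, Thomas's theorem \cite{Thomas} gives a strict dimension hierarchy within the class of compact connected abelian groups.

\section{Preliminaries}\label{S:prelim}

Fix a compatible metric $d$ on $Q$. If $K\subseteq Q$ and $\varphi\colon K\to Q$, set $\|\varphi\|:=\sup_{p\in K}d(\varphi(p),p)$. A {\bf family of compacta} consists of a Polish space $Y$, a continuous map $y\mapsto K_y$ from $Y$ to $\K(Q)$, and sets $\Iso(y,y')$ of homeomorphisms $K_y\to K_{y'}$. These sets must contain the identity maps, be closed under composition and inversion, and satisfy:
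\begin{itemize}
\item[$(*)$] if $y_i\to y$, $y_i'\to y'$, and the graphs of $\varphi_i\in\Iso(y_i,y_i')$ converge to the graph of a homeomorphism $\varphi\colon K_y\to K_{y'}$, then $\varphi\in\Iso(y,y')$.
\end{itemize}
We write $y\cong y'$ if $\Iso(y,y')\neq\emptyset$. By $(*)$, the relation $\varphi\in\Iso(y,y')$ is Borel, and $\Aut(y):=\Iso(y,y)$ is closed in $\H(K_y)$. So $\Aut(y)$ is discrete whenever it is countable.

One example is $Y=\K(Q)$ with all homeomorphisms. Another comes from any Borel action of $\H(K)$ on a standard Borel space $Y$. Choose a Polish topology which makes the action continuous \cite[Theorem 5.2.1]{BK}, and set $K_y=K$ and $\Iso(y,y')=\{\varphi\colon \varphi\cdot y=y'\}$.

Fix $n\geq 1$ from now on. Let $L\cong \mathrm{SO}_0(n+1,1)$ be the group of orientation preserving M\"obius transformations of $S^n$. Give it a left invariant Riemannian metric, also denoted by $d$, of injectivity radius greater than $1$, and set $|u|:=d(1,u)$. Let $T_0$ be the infinite rooted binary tree, edges included, and let $T=T_0\cup\partial T$ be its end compactification. Vertices are finite binary words, and $T_v\subseteq T$ is the copy of $T$ rooted at $v$. Consider the Polish groups
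\[X:=\{x\in C(T_0,L)\colon x(\mathrm{root})=1\}\quad\text{and}\quad G:=\{g\in C(T,L)\colon g(\mathrm{root})=1\},\]
with their compact--open topologies, and set $|g|:=\max_t|g(t)|$ for $g\in G$. The group $G$ acts freely on $X$ by left multiplication. Let $E_n$ be the orbit equivalence relation. Notice that $gx$ is as close to $x$ as we like if $g$ equals $1$ up to a large enough depth, regardless of the size of $g$.

An element of $X$ is {\bf supported} in a set if it equals $1$ elsewhere. For $z\in X$, let $z^v$ be the copy of $z$ supported in $T_v$. For $u\in L$ with $|u|<1$, let $\hat u\in G$ follow the shortest geodesic from $1$ to $u$ along the two edges at the root, and equal $u$ beyond them. We write $u^v$ for $\hat u^v$. Fix a countable dense subgroup $\Lambda\leq L$. Fix also a countable dense subgroup $\Gamma\leq G$ which is closed under all maps $g\mapsto g^v$ and contains $\hat u$ for all $u\in\Lambda$ with $|u|<1$.

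A {\bf homomorphism} into a family of compacta is a Borel map $f\colon X\to Y$ with $f(gx)\cong f(x)$ for all $g\in G$ and $x\in X$. When $f$ is understood we write $K_x$ for $K_{f(x)}$. A {\bf cocycle} for $f$ consists of a $\Gamma$--invariant dense $G_\delta$ set $C\subseteq X$ and maps $\alpha(g,z)\in\Iso(f(z),f(gz))$, for $g\in\Gamma$ and $z\in C$, so that $\alpha(g'g,z)=\alpha(g',gz)\alpha(g,z)$ and:
\begin{itemize}
\item[(A)] $f$ is continuous on $C$, and so is the map $z\mapsto\mathrm{graph}\,\alpha(g,z)$ for each $g\in\Gamma$;
\item[(B)] for all $x\in C$ and $\eps>0$ there are a neighborhood $U$ of $x$ and $\delta>0$ so that $\|\alpha(g,z)\|<\eps$ whenever $|g|<\delta$ and $z,gz\in U\cap C$.
\end{itemize}

\begin{lemma}\label{L:cocycle}
Let $f$ be a homomorphism and let $D\subseteq X$ be a comeager set on which $\Aut(f(x))$ is countable. There are a vertex $v$ and $\xi\in X$ so that the homomorphism $f'(z):=f(z^v\xi)$ has a cocycle $(C,\alpha)$ with $z^v\xi\in D$ for all $z\in C$.
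\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\rho(z,z'):=\inf\{\|\varphi\|\colon\varphi\in\Iso(f(z),f(z'))\}$, a pseudometric on each orbit. We find a comeager set $C_0$ on which (B) holds for all $g\in G$, with $\rho(z,gz)$ in place of $\|\alpha(g,z)\|$.

For rational $\eps,\delta>0$, let $A_{\eps,\delta}$ be the set of $z$ so that $\rho(z,gz)<\eps$ for comeager many $g$ with $|g|<\delta$. It has the Baire property. Fix $z$. As $C(K_z,Q)$ is separable, $G$ is a countable union of analytic sets, each of which sends $z$ to points at mutual $\rho$--distance less than $\eps$. Comeager many $g$ belong to one of these sets which is comeager near $g$, and for such $g$ we have $gz\in\bigcup_\delta A_{\eps,\delta}$. By the Kuratowski--Ulam theorem, $\bigcup_\delta A_{\eps,\delta}$ is comeager. Let $C_0$ be a comeager set which is contained in all these unions and on which each $A_{\eps,\delta}$ is relatively open. If $z,gz\in A_{\eps,\delta}$ and $|g|<\delta$, then a generic $a$ near $g$ satisfies $\rho(z,az)<\eps$ and $\rho(gz,az)<\eps$. Hence $\rho(z,gz)<2\eps$, as required.

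\emph{Step 2.} The infimum of $\|\varphi\|$ over the nontrivial $\varphi\in\Aut(f(z))$ is a Baire measurable function of $z$ which is positive on $D$. With Step 1, this gives $\eta,\delta_0>0$, a nonempty open set $U$, and a comeager set $D'\subseteq D$, so that for $z\in U\cap D'$:
\begin{itemize}
\item every nontrivial $\varphi\in\Aut(f(z))$ has $\|\varphi\|\geq\eta$;
\item $\rho(z,gz)<\eta/3$ whenever $|g|<\delta_0$ and $gz\in U\cap D'$.
\end{itemize}
We may assume that membership in $U$ depends only on the values up to the depth of some vertex $v$. By Kuratowski--Ulam there is $\xi\in U$ with $z^v\xi\in U\cap D'$ for all $z$ in a $\Gamma$--invariant dense $G_\delta$ set $C$. Since $(gz)^v\xi=g^vz^v\xi$ and $|g^v|=|g|$, the map $f'$ is a homomorphism which has both properties above on all of $C$.

\emph{Step 3.} For $z\in C$ and $g\in\Gamma$ with $|g|<\delta_0$, there is now a unique $\beta(g,z)\in\Iso(f'(z),f'(gz))$ with $\|\beta(g,z)\|<\eta/3$. It is Borel in $z$. If $|g|,|g'|,|g'g|<\delta_0$, then $\beta(g'g,z)=\beta(g',gz)\beta(g,z)$, because the two sides differ by an automorphism which moves points by less than $\eta$.

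Contracting $T$ to its root shows that $G$ and its balls $\{|g|<\delta\}$ are contractible, so we can extend $\beta$ by monodromy. Given $g\in\Gamma$, take a path from $1$ to $g$, subdivide it finely, move the division points slightly into $\Gamma$, and let $\alpha(g,z)$ be the composition of the values of $\beta$ along the resulting chain. By the local identity, the result is independent of the subdivision. Subdividing a homotopy in the same way shows that it is independent of the path. Hence $\alpha$ satisfies the cocycle identity and extends $\beta$. Borel maps are continuous on a comeager set, so (A) holds after shrinking $C$. Shrinking $C$ again, (B) follows from Step 1 for $f'$ and the uniqueness of $\beta$.
\end{proof}

\section{The outline of the proof}

Call a homomorphism $f$ {\bf small} if $\Aut(f(x))$ is countable for comeager many $x$ and one of the following holds:
\begin{itemize}
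\item[(a)] $\dim K_x<n$ for comeager many $x$;
\item[(b)] there is a compact $n$--manifold $M$ with $K_x=M$ for all $x$.
\end{itemize}
Call $h\in X$ {\bf broken} if there are $\tau\neq1$ in $L$ and vertices $v_1,v_2,\ldots$ converging to an end, so that $h$ equals $\tau$ on $T_{v_j}\cap T_0$ for odd $j$ and equals $1$ there for even $j$. A broken element is not in $G$. Both theorems will follow from the next proposition, which implies that no small homomorphism is a reduction of $E_n$.

\begin{proposition}\label{P:main}
If $f$ is a small homomorphism, then every comeager subset of $X$ contains points $x$ and $hx$, with $h$ broken, so that $f(x)\cong f(hx)$.
\end{proposition}

We derive this from two lemmas, which are proved in Sections \ref{S:chord} and \ref{S:steer}.

\subsection{Two Lemmas}
A {\bf cube} in a topological group is a continuous map $c$ from $[0,1]^n$ into it. A {\bf chord} of $c$ is a pair $(c(s),c(t))$ where $s$ and $t$ lie on opposite faces of $[0,1]^n$. The first lemma contains all of the dimension theory. It says that, deep in the tree, no point can distinguish the two ends of every chord.

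\begin{lemma}\label{L:chord}
Let $(C,\alpha)$ be a cocycle for a small homomorphism. After shrinking $C$, the following holds for every $x\in C$, every cube $c$ in $\{u\in L\colon|u|<1\}$, every $\eps>0$ and every vertex $v$. There is a vertex $w$ strictly below $v$ so that for each $p\in K_x$ there are $u,u'\in\Lambda$, within $\eps$ of the two entries of a chord of $c$, with
\[d\big(\alpha(u^w,x)p,\ \alpha(u'^w,x)p\big)<\eps.\]
\end{lemma}

The second lemma is about $L$ alone. It says that chords can be used to travel in any direction, even when an opponent chooses them.

\begin{lemma}\label{L:steer}
Let $0<\delta<1$, let $\eta>0$, and let $\sigma\in L$ with $|\sigma|<\delta$. There are cubes $c_1,\ldots,c_J$ in $\{u\in L\colon |u|<\delta\}$ so that Player I has a winning strategy in the following game. For $j=J,J-1,\ldots,1$, Player II picks a chord of $c_j$, and then Player I orders its entries as $(u_j,u_j')$. Set $z_j:=u_j^{-1}u_j'$. Player I wins if there are $j_1<\cdots<j_r$ with
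\[|z_{j_1}\cdots z_{j_i}|<\delta\ \text{ for all } i\leq r\quad\text{and}\quad d(z_{j_1}\cdots z_{j_r},\sigma)<\eta.\]
\end{lemma}

\subsection{Proof of Proposition \ref{P:main}}
If $h$ is broken then so is $h^v$. Hence, by Lemma \ref{L:cocycle}, we may assume that $f$ has a cocycle $(C,\alpha)$, and it suffices to find $x$ and $hx$ in $C$. Shrink $C$ as in Lemma \ref{L:chord}, and fix $\tau\in\Lambda$ with $0<|\tau|<1$.

\begin{claim}\label{C:drift}
For every $x\in C$, every $\eps>0$ and every vertex $v$, there is $g\in\Gamma$ which is supported in $T_v$, equals $\tau$ on some subtree $T_w$, and satisfies $\|\alpha(g,x)\|\leq3\eps$.
\end{claim}

\begin{proof}
By (B), after replacing $v$ with a deeper vertex, there is $\delta_*>0$ so that
\begin{equation}\label{E:small}
\|\alpha(a,bx)\|<\eps\quad\text{whenever } a,b\in\Gamma \text{ are supported in } T_v \text{ and } |a|<\delta_*.
\end{equation}
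Choose $0<\delta<1/2$ so that $|u'u^{-1}|<\delta_*$ whenever $|u|\leq2$ and $d(u,u')\leq7\delta$. Choose $1=\tau_0,\tau_1,\ldots,\tau_P=\tau$ in $\Lambda$ with $|\tau_i|<1$, so that each $\sigma_i:=\tau_{i-1}^{-1}\tau_i$ has $|\sigma_i|<\delta$. Let $\eta>0$ be so small that, whenever $d(\sigma_i',\sigma_i)<\eta$ for all $i$, we have $d(\sigma_1'\cdots\sigma_i',\tau_i)<\delta$ for all $i$. Apply Lemma \ref{L:steer} to each $\sigma_i$ and concatenate the resulting lists of cubes. This gives cubes $c_1,\ldots,c_J$, divided into $P$ consecutive segments. Finally, choose $0<\theta<\delta$ so that, in a product of at most $2J$ factors of norm less than $\delta$, moving each factor by at most $\theta$ moves the product by less than $\delta$.

We work with levels $l=1,\ldots,2J$, where the levels $2j-1$ and $2j$ belong to the segment of $c_j$. Starting from $v_0=v$, $\eps_1=\eps$ and $U_1=X$, we choose for each $l$ in turn a vertex $v_l$, a finite set $F_l\subseteq\{u\in\Lambda\colon|u|<2\delta\}$, a neighborhood $U_{l+1}$ of $x$, and $\eps_{l+1}>0$, with the following properties.
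\begin{itemize}
\item[(i)] $v_l$ is strictly below $v_{l-1}$, and $bx\in U_l$ for every $b$ supported in $T_{v_l}$.
\item[(ii)] If $l=2j-1$, then every $u$ with $|u|<\delta$ is within $\theta$ of $F_l$.
\item[(iii)] If $l=2j$, then for all $z\in U_{l+1}\cap C$ and $p\in K_z$ there are $u,u'\in F_l$, within $\theta$ of the entries of a chord of $c_j$, with $d(\alpha(u^{v_l},z)p,\alpha(u'^{v_l},z)p)<\eps_l/3$.
\item[(iv)] If $u\in F_l$, $z,z'\in U_{l+1}\cap C$, $p\in K_z$, $p'\in K_{z'}$ and $d(p,p')<\eps_{l+1}$, then $d(\alpha(u^{v_l},z)p,\alpha(u^{v_l},z')p')<\eps_l/3$.
\end{itemize}
For (iii), Lemma \ref{L:chord} gives $v_l$ and a suitable pair for each $p\in K_x$. By (A), that pair also works for all $(z,p')$ near $(x,p)$, so finitely many pairs suffice by compactness. Property (iv) follows from (A), as $F_l$ is finite. Let $w_i$ be the vertex at the first level of the $i$-th segment, and set
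\[g:=\sigma_1^{w_1}\sigma_2^{w_2}\cdots\sigma_P^{w_P}.\]
This element is supported in $T_v$, and it equals $\tau$ on $T_w$ for every $w$ strictly below $w_P$.

Fix $p\in K_x$. For $l=2J,\ldots,1$ we choose nonempty sets $A_l\subseteq F_l$ so that
\[S_l:=\{\alpha(b_l^{v_l}b_{l+1}^{v_{l+1}}\cdots b_{2J}^{v_{2J}},x)p\colon b_k\in A_k\text{ for all }k\geq l\}\]
has diameter less than $\eps_l$. Start with $S_{2J+1}=\{p\}$. At a level $l=2j$, take any element $\alpha(b,x)p$ of $S_{l+1}$, apply (iii) to it with $z=bx$, and let $A_l$ be the resulting pair. Let Player II play the corresponding chord of $c_j$, and let the winning strategy for that segment order it as $(u_j,u_j')$. At the level $l=2j-1$, let $A_l$ consist of one element within $\theta$ of $u_j^{-1}$. In both cases, the bound on the diameter of $S_l$ follows from the bound for $S_{l+1}$ together with (i), (iii) and (iv).

Now consider two words of length $2J$. In the first, the letters at the levels $2j-1$ and $2j$ are $u_j^{-1}$ and $u_j$, for every $j$. The second is the same, except that $u_j$ is replaced by $u_j'$ at the indices $j$ which witness that Player I has won in each segment. Replace the $l$-th letter of each word by an element of $A_l$ within $\theta$ of it, and let
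\[a=a_1^{v_1}\cdots a_{2J}^{v_{2J}}\quad\text{and}\quad b=b_1^{v_1}\cdots b_{2J}^{v_{2J}}\]
be the resulting elements of $\Gamma$. Both $\alpha(a,x)p$ and $\alpha(b,x)p$ lie in $S_1$.

Let $t\in T_{v_1}$, let $l$ be the largest level with $t\in T_{v_l}$, and suppose that $l$ is in the $i$-th segment. Then $a(t)$ is within $2\delta$ of $a_1\cdots a_{l-1}$, and hence within $3\delta$ of the product of the first $l-1$ letters of the first word. The same holds for $b(t)$ and the second word. For the first word, this product is $1$ or $u_j^{-1}$. For the second word it is within $3\delta$ of $\tau_{i-1}$: the earlier segments give an element within $\delta$ of $\tau_{i-1}$, the current segment gives a factor of norm less than $\delta$, and there may be one more factor $u_j^{-1}$. Moreover, $d(g(t),\tau_{i-1})<\delta$. Therefore $|a(t)|<4\delta$ and $d(b(t),g(t))<7\delta$. Since $a,b,g$ are supported in $T_{v_1}$, we get $|a|<\delta_*$ and $|bg^{-1}|<\delta_*$. By \eqref{E:small},
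\[d(\alpha(g,x)p,p)\leq d(\alpha(g,x)p,\alpha(b,x)p)+d(\alpha(b,x)p,\alpha(a,x)p)+d(\alpha(a,x)p,p)<3\eps.\]
The element $g$ does not depend on $p$, so the claim follows.
\end{proof}

Write $C=\bigcap_{j\geq0} O_j$ with each $O_j$ open, and fix $x_0\in C$. Using Claim \ref{C:drift}, choose recursively integers $k_j\geq k_{j-1}+2$ and elements $g_j\in\Gamma$, supported in $T_{0^{k_j}1}$ and equal to $\tau$ on a subtree, and set $x_j:=g_jx_{j-1}$. We take $k_j$ so large that every element of $X$ supported in $T_{0^{k_j}}$ keeps $x_{j-1}$ inside $O_{j-1}$. We also take $\|\alpha(g_j,x_{j-1})\|$ so small that the maps $\varphi_j:=\alpha(g_j\cdots g_1,x_0)$ converge uniformly to an injective map $\varphi$. For this it suffices that, for each $j$, the sum of all later displacements is less than $2^{-j}$ and less than a third of $\min\{d(\varphi_jp,\varphi_jq)\colon d(p,q)\geq 1/j\}$.

The product $h:=\prod_jg_j$ is an element of $X$. It is broken, since it equals $1$ on each $T_{0^{k_j+1}1}$. By construction $x_j\to hx_0$ and $hx_0\in C$, so $f(x_j)\to f(hx_0)$ by (A). Thus $\varphi$ is a homeomorphism from $K_{x_0}$ onto $K_{hx_0}$, and $f(x_0)\cong f(hx_0)$ by $(*)$. \qed

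\subsection{The Borel reductions}
It remains to map $E_n$ into the problems of Theorems \ref{T:manifolds} and \ref{T:continua} in a way which separates $x$ from $hx$ when $h$ is broken.

\begin{proof}[Proof of Theorem \ref{T:manifolds}]
Let $\dim N=n+1$, so that $M$ falls under either (a) or (b). Embed $[0,1]\times S^n$ in the interior of $N$. Let $\kappa\colon[0,1]\to T$ be the contour path of the tree. This is a continuous surjection which starts and ends at the root and visits each end exactly once. The set $Z:=\kappa^{-1}(\partial T)\times S^n$ is closed and nowhere dense. Each $x\in X$ defines a homeomorphism $\bar x$ of $N\setminus Z$ by
\[\bar x(t,s):=\big(t,\,x(\kappa(t))s\big),\]
extended by the identity outside $[0,1]\times S^n$. If $g\in G$, then $\bar g$ extends to $N$, and $g\mapsto\bar g$ embeds $G$ as a closed subgroup of $\H(N)$. If $h$ is broken, then $\bar h$ has no continuous extension to $N$.

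For (1), induce the action of $G$ on $X$ up to $\H(N)$, as in \cite[Theorem 3.5.2]{Gao}. The stabilizers of the induced action are conjugates of the original ones, so it is free, and $E_n$ reduces to it. A reduction as in (1) would therefore give a small homomorphism which is a reduction of $E_n$. This contradicts Proposition \ref{P:main}.

For (2), let $W:=\mathrm{int}(N)\setminus Z$. Choose closed balls $B_i\subseteq W$ whose interiors form a base for $W$, and $\psi_i\in\H(N)$ moving exactly the interior points of $B_i$. Set $\Psi(x):=(\bar x\psi_i\bar x^{-1})_{i}\in\H(N)^{\N}$, where each term is extended to $Z$ by the identity. This map is Borel, and $\bar g$ conjugates $\Psi(x)$ to $\Psi(gx)$ for $g\in G$. Conversely, a conjugacy from $\Psi(x)$ to $\Psi(y)$ sends $\bar x(\mathrm{int}B_i)$ onto $\bar y(\mathrm{int}B_i)$ for every $i$, so it equals $\bar y\bar x^{-1}$ on the dense set $W$. Hence $\Psi(x)$ has trivial centralizer, and it is not conjugate to $\Psi(hx)$ when $h$ is broken. Composing $\Psi$ with a reduction as in (2) contradicts Proposition \ref{P:main}.
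\end{proof}

\begin{proof}[Proof of Theorem \ref{T:continua}]
As in \cite{dGW}, repeatedly attach short arcs to $T$, away from $\partial T$, to obtain a dendrite $D\supseteq T$ whose branch points are dense and have pairwise distinct orders. Collapsing the added pieces gives a retraction $r\colon D\to T$ with $r^{-1}(\partial T)=\partial T$. The points of $\partial T$ are endpoints of $D$, and $D_0:=D\setminus\partial T$ is connected and has no nontrivial homeomorphism. Fix $o\in S^n$ and set
\[K(x):=\big\{\big(q,\,x(r(q))o\big)\colon q\in D_0\big\}\cup(\partial T\times S^n)\subseteq D\times S^n.\]
This is an $n$--dimensional compactum which depends on $x$ in a Borel way. For $g\in G$, the map $(q,s)\mapsto(q,g(r(q))s)$ sends $K(x)$ homeomorphically onto $K(gx)$.

Let $X_0$ be the set of $x$ so that $\{x(t)o\colon t\in T_v\cap T_0\}$ is dense in $S^n$ for every vertex $v$. It is a $G$--invariant dense $G_\delta$ set. For $x\in X_0$ the copy of $D_0$ is dense in $K(x)$, so $K(x)$ is a continuum. A subcontinuum of $K(x)$ which projects onto more than one point of $D$ has a cut point. Hence $\partial T\times S^n$ is the union of all simple closed curves in $K(x)$. It follows that, for $x,y\in X_0$, every homeomorphism $K(x)\to K(y)$ preserves the copy of $D_0$ and induces the identity on $D_0$. In particular, $K(x)$ is rigid.

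Suppose that $x,hx\in X_0$, where $h$ is broken, as witnessed by $\tau$ and $(v_j)$. Choose $s\in S^n$ with $\tau s\neq s$, and $t_j\in T_{v_j}\cap T_0$ with $x(t_j)o\to s$. The points above $t_j$ converge in $K(x)$ but not in $K(hx)$, so these continua are not homeomorphic. Now a reduction as in (1) or (2), composed with $x\mapsto K(x)$ on $X_0$ and extended by a constant off $X_0$, is a small homomorphism which contradicts Proposition \ref{P:main}.
\end{proof}

\section{Proof of Lemma \ref{L:chord}}\label{S:chord}

We use two classical facts; see \cite[Chapter IV]{HW}. The first is Lebesgue's covering theorem: if every point of $[0,1]^n$ lies in at most $n$ members of a finite closed cover, then some member meets two opposite faces. The second is that an $n$--dimensional compact subset of an $n$--manifold has nonempty interior.

Fix a vertex $v$ and set $w_j:=v0^j1$. The subtrees $T_{w_j}$ are pairwise disjoint and their depths tend to infinity. For $z\in C$ and $p\in K_z$, define $\theta^z_{j,p}\in Q^\Gamma$ by
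\[\theta^z_{j,p}(g):=\alpha(g^{w_j},z)p.\]
A {\bf limit map} at $z$ is a pointwise limit of maps $\theta^z_{j,p_j}$ along an infinite set of indices $j$. By (B), a limit map $\Theta$ is uniformly continuous, in the sense that $d(\Theta(g),\Theta(g'))$ is small when $|g'g^{-1}|$ is small. So it extends continuously to $G$. By (A), its values lie in $K_z$.

\begin{claim}\label{C:dim}
After shrinking $C$, we have $\dim\Theta(c([0,1]^n))<n$ for every $x\in C$, every limit map $\Theta$ at $x$, and every cube $c$ in $G$.
\end{claim}

There are only countably many $v$, so we may assume that this holds for all of them. Let us first deduce the lemma. Suppose that $x,c,\eps,v$ form a counterexample. Then for each $j$ some $p_j\in K_x$ has no suitable pair at $w_j$. By compactness of $Q^\Gamma$, a subsequence of $\theta^x_{j,p_j}$ converges to a limit map $\Theta$. Let $\hat c$ be the cube $s\mapsto\widehat{c(s)}$ in $G$. By Claim \ref{C:dim}, the image of $\Theta\circ\hat c$ has arbitrarily fine finite closed covers in which each point lies in at most $n$ sets. Pulling these back, Lebesgue's theorem and compactness give $s,t$ on opposite faces with $\Theta(\hat c(s))=\Theta(\hat c(t))$. Choose $u,u'\in\Lambda$ within $\eps$ of $c(s),c(t)$ so that $d(\Theta(\hat u),\Theta(\hat u'))<\eps$. This pair is suitable for $p_j$ at $w_j$ for large $j$ in the subsequence, a contradiction.

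In case (a), Claim \ref{C:dim} is immediate, since $\Theta$ takes values in $K_x$. For the rest of the section we assume (b).

\begin{claim}\label{C:translate}
After shrinking $C$, if $\Theta$ is a limit map at $x\in C$ and $\gamma\in\Gamma$, then $g\mapsto\Theta(g\gamma)$ is also a limit map at $x$.
\end{claim}

\begin{proof}
For $\mathcal O$ in a countable base of $M^\Gamma$ and $i\in\N$, let $A(\mathcal O,i)$ be the set of $z\in C$ with $\theta^z_{j,p}\in\mathcal O$ for some $j\geq i$ and $p\in M$. By (A), this set is open in $C$. Shrink $C$ so that it avoids the relative boundaries of all these sets.

Let $\Theta=\lim\theta^x_{j,p_j}$, and suppose that $\Theta(\,\cdot\,\gamma)\in\mathcal O$. Set $z_j:=\gamma^{w_j}x$ and $q_j:=\alpha(\gamma^{w_j},x)p_j$. The cocycle identity gives $\theta^{z_j}_{j,q_j}(g)=\theta^x_{j,p_j}(g\gamma)$. So, for every $i$, we have $z_j\in A(\mathcal O,i)$ for all large $j$ in the sequence. Since $z_j\to x$, it follows that $x\in A(\mathcal O,i)$. This holds for all $i$ and all such $\mathcal O$, which proves the claim.
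\end{proof}

Suppose now that $\Theta=\lim\theta^x_{j,p_j}$ is a limit map at $x\in C$ and that $\Omega:=\Theta(c([0,1]^n))$ has dimension $n$. Let $\Gamma_i$ be the group of all $g\in\Gamma$ which are supported in a finite union of subtrees $T_{w_j}$ with $j\geq i$.

\begin{claim}\label{C:equi}
For every $\eps>0$ there are $i\in\N$ and $\zeta>0$ so that $d(\alpha(g,x)p,\alpha(g,x)q)\leq2\eps$ for all $g\in\Gamma_i$ and all $p,q\in\Omega$ with $d(p,q)<\zeta$.
\end{claim}

\begin{proof}
Take $U$ and $\delta$ as in (B), and $i$ with $\Gamma_ix\subseteq U$. Let $g\in\Gamma_i$ and $h,h'\in\Gamma$. By (A) and the cocycle identity,
\[\alpha(g,x)\Theta(h)=\lim_j\alpha(gh^{w_j},x)p_j.\]
For large $j$ the support of $g$ misses $T_{w_j}$, so $gh'^{w_j}=(h'h^{-1})^{w_j}gh^{w_j}$. Hence
\[|h'h^{-1}|<\delta\implies d\big(\alpha(g,x)\Theta(h),\alpha(g,x)\Theta(h')\big)\leq\eps.\]
By continuity this holds for all $h,h'\in G$. By compactness of $[0,1]^n$, there is $\zeta>0$ with the following property: if $d(\Theta c(s),\Theta c(t))<\zeta$, then there are $s',t'$ with $\Theta c(s')=\Theta c(t')$, $|c(s')c(s)^{-1}|<\delta$ and $|c(t')c(t)^{-1}|<\delta$. Now apply the implication twice.
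\end{proof}

\begin{proof}[Proof of Claim \ref{C:dim}]
The set $\Omega$ contains an open subset of $M$ which we identify with $\R^n$. Let $B_r$ be the closed Euclidean ball of radius $r$ about the origin. By (B), there is $\delta>0$ so that, for large $i$, each $\alpha(g,x)$ with $g\in\Gamma_i$ and $|g|<\delta$ moves every point of $B_5$ by Euclidean distance at most $1$. Let
\[S:=\bigcap_i\overline{\{\alpha(g,x)\!\upharpoonright\! B_5\colon g\in\Gamma_i,\ |g|<\delta\}}\subseteq C(B_5,M).\]
By Claim \ref{C:equi} and the Arzel\`a--Ascoli theorem, $S$ is compact, and every sequence $\alpha(g_i,x)$ with $g_i\in\Gamma_i$ and $|g_i|<\delta$ has a subsequence which converges on $B_5$ to an element of $S$. We will find $p$ so that $Sp:=\{\varphi(p)\colon\varphi\in S\}$ is a nonempty open subset of $\R^n$. This is absurd, since $Sp$ is compact.

First, \emph{if $\varphi,\psi\in S$, then $\varphi\circ\psi$ agrees on $B_4$ with an element of $S$.} Indeed, write $\varphi=\lim\alpha(g_i,x)$ and $\psi=\lim\alpha(g_i',x)$ as above. Passing to a subsequence of the $g_i'$, we may assume that $g_i$ and $g_i'$ have disjoint supports and, by (A), that $\alpha(g_i,g_i'x)$ is uniformly within $1/i$ of $\alpha(g_i,x)$. Then $g_ig_i'\in\Gamma_i$ has norm less than $\delta$, and $\alpha(g_ig_i',x)\to\varphi\circ\psi$ on $B_4$.

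Second, \emph{every $\varphi\in S$ is injective on $B_3$.} Each iterate $\varphi^k$ agrees on $B_4$ with an element of $S$. So it moves points by at most $1$, and $\varphi^k(B_4)\supseteq B_3$ by Brouwer's fixed point theorem. Given $\eta>0$, compactness of $S$ gives $k<l$ so that $\varphi^k$ and $\varphi^l$ are $\eta$--close on $B_4$. Then $\varphi^{l-k}$ is $\eta$--close to the identity on $B_3$. Hence two points of $B_3$ with the same image under $\varphi$ are at distance at most $2\eta$, and $\eta$ was arbitrary.

Third, \emph{there is $p\in B_1$ so that $Sp$ is a neighborhood of $p$.} Cut $[0,1]^n$ into finitely many closed subcubes, on each of which $|c(s)c(t)^{-1}|<\delta/2$. Their images under $\Theta\circ c$ cover $B_1$. So there are a subcube $P$ and $s\in P$ so that $\Theta c(s)$ is interior to both $B_1$ and $\Theta c(P)$. If $\gamma\in\Gamma$ is close enough to $c(s)$, then the same is true of $p:=\Theta(\gamma)$, and $c(P)\subseteq\{h\gamma\colon|h|<\delta\}$. By Claim \ref{C:translate}, $\Theta(\,\cdot\,\gamma)=\lim\theta^x_{j,q_j}$ for some points $q_j$, and evaluating at $1$ shows that $q_j\to p$. For $h\in\Gamma$ with $|h|<\delta$ we get
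\[\Theta(h\gamma)=\lim_j\alpha(h^{w_j},x)q_j\in Sp.\]
As $Sp$ is closed, it contains $\Theta c(P)$.

Finally, let $\varphi\in S$. We have $Sp\subseteq B_2$, so $\varphi(Sp)\subseteq Sp$ by the first point. By the other two points and invariance of domain, $\varphi(Sp)$ is a neighborhood of $\varphi(p)$. Thus $Sp$ is open.
\end{proof}

\section{Proof of Lemma \ref{L:steer}}\label{S:steer}

We begin with the one property of the M\"obius group that we need. Let $\mathfrak l$ be the Lie algebra of $L$, which is simple.

\begin{claim}\label{C:codim}
Every proper subalgebra $\mathfrak h$ of $\mathfrak l$ has codimension at least $n$.
\end{claim}

\begin{proof}
We may assume that $\mathfrak h\neq0$. Its normalizer $P$ is then a proper closed subgroup of $L$, and $L/P$ is a connected manifold of dimension $k$ with $1\leq k\leq\operatorname{codim}\mathfrak h$. By simplicity, the subgroup $\mathrm{SO}(n+1)$ acts on $L/P$ with finite kernel. Being compact, it preserves a Riemannian metric. The isometry group of a connected Riemannian $k$--manifold has dimension at most $k(k+1)/2$; see \cite[Chapter II]{Kob}. Hence $n(n+1)/2\leq k(k+1)/2$, and $k\geq n$.
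\end{proof}

Fix a basis $Y_1,\ldots,Y_m$ of $\mathfrak l$. For each $n$--element set $I\subseteq\{1,\ldots,m\}$ and each integer $q\geq1$, consider the cube
\[c_{I,q}(s):=\exp\Big(\frac1q\sum_{i\in I}s_iY_i\Big),\qquad s\in[0,1]^I.\]
Let $e_1,e_2,\ldots$ list those cubes $c_{I,q}$ which lie in the connected open set $V:=\{u\colon|u|<\delta\}$. Let $Z_i$ be the compact set of all $u^{-1}u'$, where $(u,u')$ is a chord of $e_i$. Call a word in elements of $L$ {\bf good} if the products of all its initial segments lie in $V$ and its full product is within distance less than $\eta$ of $\sigma$.

\begin{claim}\label{C:word}
For every $(\zeta_i)\in\prod_iZ_i$ there is a good word in the elements $\zeta_i^{\pm1}$.
\end{claim}

\begin{proof}
Fix $I$, and let $\zeta_{I,q}=c_{I,q}(s)^{-1}c_{I,q}(t)$ be the element chosen for the cube $c_{I,q}$. Then
\[q\log\zeta_{I,q}=\sum_{i\in I}(t_i-s_i)Y_i+O(1/q),\qquad\text{where }\max_i|t_i-s_i|=1.\]
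So, along a subsequence, $q\log\zeta_{I,q}$ converges to a nonzero vector $A_I$ in the span of $\{Y_i\colon i\in I\}$. The subalgebra generated by the $A_I$ meets every coordinate $n$--plane nontrivially. A subspace of codimension at least $n$ meets some coordinate $n$--plane only in $0$. Hence, by Claim \ref{C:codim}, the $A_I$ generate $\mathfrak l$.

Chow's theorem \cite{Chow} says that any two points of a connected manifold can be joined by finitely many pieces of integral curves of a given bracket generating family of vector fields. Applied to the left invariant fields $A_I$ on $V$, it gives
\[\sigma=\exp(t_1A_{I_1})\cdots\exp(t_kA_{I_k}),\]
where the corresponding broken path stays in $V$. Along our subsequence, $\zeta_{I,q}^{\lfloor qt\rfloor}\to\exp(tA_I)$ uniformly for bounded $t$. So replacing each factor by a suitable power of some $\zeta_{I,q}$ gives a good word.
\end{proof}

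\begin{proof}[Proof of Lemma \ref{L:steer}]
A good word remains good when its letters are moved slightly. By Claim \ref{C:word} and compactness of $\prod_iZ_i$, there are $k,R\in\N$ and $\theta>0$ with the following property. For every $(\zeta_1,\ldots,\zeta_k)\in Z_1\times\cdots\times Z_k$, some word of length at most $R$ in the $\zeta_i^{\pm1}$ is good, and remains good when each occurrence of a letter is moved by less than $\theta$. Partition each of $Z_1,\ldots,Z_k$ into at most $B$ pieces so that every piece, and the set of inverses of every piece, has diameter less than $\theta$.

The list $c_1,\ldots,c_J$ consists of $RB^k$ rounds. Each round consists of $k$ runs, and the $i$-th run consists of $B+1$ copies of $e_i$. When Player II picks a chord $(u,u')$, Player I looks at the piece containing $u^{-1}u'$. If this piece has not yet appeared in the current run, Player I keeps the order $(u,u')$, and otherwise reverses it.

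In every run some piece appears twice. For that piece, the run contains one $z_j$ which lies in it and another whose inverse lies in it. Record one such piece for each run. There are at most $B^k$ possible records for a round, so some $R$ rounds have the same record. Pick $\zeta_i$ in the $i$-th piece of that record, and take a word for $(\zeta_1,\ldots,\zeta_k)$ as in the first paragraph. Each of these $R$ rounds contains, for every $i$, elements $z_j$ within $\theta$ of $\zeta_i$ and of $\zeta_i^{-1}$. Spelling the word with one letter from each round, in increasing order of the indices, gives a good word $z_{j_1}\cdots z_{j_r}$ with $j_1<\cdots<j_r$. So Player I wins.
\end{proof}

\end{document}
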